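# Topological recursion for K3-fibred Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Topological recursion computes the B-model of the non-compact Calabi–Yau threefolds which reduce to a spectral curve. We extend it to compact Calabi–Yau threefolds with a Lefschetz fibration in K3 surfaces. The periods of the fibres define a quantum Airy structure, once three zero modes coming from the automorphisms of the base have been fixed. We prove that the resulting free energies are independent of this gauge fixing and recover special geometry in genus zero. They solve the holomorphic anomaly equations in all genera, with the predicted constant in genus one and with no integration constant left to choose. They also satisfy the conifold gap condition and are compatible with conifold transitions.

## 1 Introduction

### 1.1 From spectral curves to compact threefolds

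Bershadsky, Cecotti, Ooguri and Vafa [BCOV] predicted that the moduli space of a Calabi–Yau threefold carries functions $F_g$ quantising its periods. Their holomorphic anomaly equations determine $F_g$ from lower genera only up to a holomorphic function. The predicted gap at conifold points [GV, HKQ] reduces this ambiguity but in general does not remove it.

For threefolds $vw=H(x,y)$, the topological recursion (TR) of the curve $H=0$ selects a solution [EO, EMO]. For mirrors of toric threefolds it is the one required by Gromov–Witten theory [BKMP, EO2, FLZ]. Kontsevich and Soibelman [KS] explained the mechanism: the moduli space of the curve is a reduction of a quadratic Lagrangian, and the latter has a quantisation, called a quantum Airy structure. Andersen, Borot, Chekhov and Orantin asked whether Airy structures can reach non-semisimple theories, and whether they arise from Kähler manifolds [ABCO, Problems 12.4 and 12.6]. Compact Calabi–Yau threefolds are a basic test for both questions. They come with no spectral curve, and their Frobenius manifolds are nowhere semisimple.

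We show that a K3 fibration can replace the spectral curve.

### 1.2 Main results

A *Calabi–Yau threefold* is here a smooth projective threefold $X$ with trivial canonical bundle and $H^1(X,\mathcal O)=0$. A *Lefschetz K3 fibration* is a morphism $\pi:X\to\mathbb P^1$ whose general fibre is a K3 surface and whose critical points are non-degenerate, with distinct values $u_1,\dots,u_r$. The Euler number is then $e(X)=48-r$. General hypersurfaces of bidegree $(2,4)$ in $\mathbb P^1\times\mathbb P^3$ are examples.

Equip $H=H^3(X,\mathbb C)$ with the symplectic form $\{\alpha,\beta\}=\pm\frac1{2\pi\mathrm i}\int\alpha\wedge\beta$, the universal sign being fixed by Lemma 2.2. Let $\Omega$ be a holomorphic volume form. The Gauss–Manin connection identifies the tangent space to the moduli space of pairs $(X,\Omega)$ with $T=H^{3,0}\oplus H^{2,1}$, by $v\mapsto\nabla_v\Omega$.

A *polarisation* is a Lagrangian complement $\mathcal A$ of $T$ in $H$. If $\mathcal A$ is flat, the class of $\Omega$ in $H/\mathcal A$ gives *special coordinates*. We identify cycles with cohomology classes, so these coordinates are the periods of $\Omega$ on $\mathcal A$.

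**Theorem 1.1.** *The data $(X,\pi,\Omega,\mathcal A)$ canonically determine tensors $F_{g,n}\in\mathrm{Sym}^nT^*$, for $n\ge0$ and $2g-2+n>0$. They are computed from a quantum Airy structure by formula (3.4). With $F_g=F_{g,0}$, they have the following properties.*

1. *$F_{0,3}$ is the Yukawa coupling $C(v,v',v'')=\{\nabla_{v''}\Omega,\nabla_v\nabla_{v'}\Omega\}$. The function $F_g$ is homogeneous of degree $2-2g$ in $\Omega$, and $F_{1,1}(\Omega)=1+e(X)/24$.*
2. *If $\mathcal A$ is flat, $F_{g,n}$ is holomorphic and $F_{g,n+1}$ is its derivative in special coordinates.*
3. *A change of polarisation acts by the Feynman rule (4.2). For $\mathcal A=\overline T$, the holomorphic anomaly equations (4.3)–(4.4) hold in every genus.*

Next consider a flat projective family of Gorenstein threefolds $X_b$ over a polydisc $B$, with flat maps to $\mathbb P^1$ and a generator $\Omega$ of the relative dualising sheaf. We assume:

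- the general member is a Calabi–Yau threefold with a Lefschetz K3 fibration;
- the fibres of $X_0$ are K3 surfaces, generically smooth, with singularities of type $A$ only;
- the singular points of $X_0$ are ordinary double points, located at nodes of fibres;
- $\pi$ has at least one non-degenerate critical point in the smooth locus of $X_0$.

Let $S_j$ be the vanishing spheres of the double points, and $t_j=\frac1{2\pi\mathrm i}\int_{S_j}\Omega$. Let $\mathcal A$ be a flat Lagrangian containing the $S_j$ and *regular at $0$* in the sense of Section 5.1. A general Lagrangian containing the $S_j$ is regular. So is any whose periods are part of a coordinate system at $0$, and so is any polarisation of $X_0$ when $X_0$ is sm.ooth.

**Theorem 1.2.**

1. *If $X_0$ is smooth, all $F_{g,n}$ extend holomorphically to $0$.*
2. *(Conifold gap.) In general,*
$$F_{1,1}+\frac1{12}\sum_j\mathrm d\log t_j\qquad\text{and}\qquad F_g-\frac{B_{2g}}{2g(2g-2)}\sum_jt_j^{2-2g}\quad(g\ge2)$$
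*extend holomorphically to $0$. Here $B_{2g}$ is the Bernoulli number.*
3. *(Conifold transitions.) Suppose $X_0$ has a projective small resolution $\widehat X$ on which $\pi$ is Lefschetz. Then the value at $0$ of the second expression is $F_g(\widehat X)$, in the polarisation $\mathcal A/\mathrm{span}(S_j)$.*

### 1.3 Outline

Section 2 builds a symplectic space from the periods of the fibres. A kernel playing the role of $\omega_{0,2}$ does not exist, and Hodge theory shows that the obstruction is exactly $\mathfrak{sl}_2$. Section 3 overcomes this with a Faddeev–Popov determinant and proves gauge independence. Theorems 1.1 and 1.2 are proved in Sections 4 and 5. Section 6 treats the hypersurfaces of bidegree $(2,4)$, for which we identify genus one with analytic torsion. Section 7 lists open problems.

### 1.4 Comments

For curves in foliated surfaces, the reduction picture is due to [KS]; see also [CNST]. Several of our ingredients are known:

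- TR is a Gaussian transform of Witten–Kontsevich tau functions [KO, DOSS].
- Local systems with reflection monodromy can serve as its input [M].
- The anomaly equations express a change of polarisation [ABK].
- K3 fibrations reduce to spectral curves in suitable local limits [KLMVW].

For spectral curves, the gap and the behaviour of the regular part are studied in [Br, FCCZ, CCFZ]. Our comparison with a Gaussian neck is close to the last two of these works.

Other approaches to the compact B-model use quantum field theory [CL] or categorical enumerative invariants [Co]. On the Gromov–Witten side, the anomaly equations are known for the quintic [CGL, GJR].

What is new here, to our knowledge, is a recursion on the complex moduli space of a compact threefold, whose only input is a variation of Hodge structure on $\mathbb P^1$, together with Theorems 1.1 and 1.2. We do not prove that our $F_g$ agree with the other constructions or with Gromov–Witten invariants of a mirror. Nor do we prove that they are independent of $\pi$ when $X$ has several fibrations.

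## 2 Periods of a K3 fibration

### 2.1 Bounded sections

In this subsection $X$ may be any threefold satisfying the assumptions made on $X_0$. Choose a coordinate $x$ on $\mathbb P^1$ such that the fibre at infinity is smooth. Away from the singular fibres, equip $R^2\pi_*\mathbb C$ with $(\cdot,\cdot)$, the *negative* of the intersection form. Define a one-form with values in this local system by
$$\omega=[\Omega/\mathrm dx]\,\mathrm dx .$$

By simultaneous resolution of rational double points, the local monodromies are finite. After a finite local base change, the variation of Hodge structure extends over each singular fibre, and $\omega/\mathrm dx$ extends to a nowhere vanishing section of $H^{2,0}$.

We write $\mathfrak{sl}_2$ for the holomorphic vector fields on $\mathbb P^1$.

**Lemma 2.1.** *Let $\varphi$ be a holomorphic section of $R^2\pi_*\mathbb C\otimes\mathcal O$ over the smooth fibres, bounded near the singular ones. Then $\varphi$ is the sum of $\iota_\xi\omega$, for some $\xi\in\mathfrak{sl}_2$, and a flat section.*

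**Proof.** The one-form $(\varphi,\omega)$ is holomorphic on $\mathbb P^1$. So is the quadratic differential $(\mathrm d\varphi,\omega)$, since its coefficient is $o(|x-u|^{-1})$ near a critical value $u$. Both therefore vanish.

Hence $\varphi$ has no $(0,2)$ component. Its component $s=\varphi^{1,1}$ is then a holomorphic section of $H^{1,1}$, killed by the Higgs field $\theta:H^{1,1}\to H^{0,2}$. Griffiths' curvature formula [S, §7] gives, in the Hodge metric,
$$\partial_x\partial_{\bar x}|s|^2=|D's|^2+|\theta^*s|^2 .$$
A bounded subharmonic function on a punctured sphere is constant. Thus $D's=\theta^*s=0$, and $s$ is flat.

Finally, $\varphi-s$ is a bounded holomorphic section of $H^{2,0}$. It equals $\iota_\xi\omega$ with $\xi$ holomorphic, because $\omega$ vanishes nowhere. $\square$

### 2.2 The symplectic space

Now let $\pi$ be Lefschetz. The monodromy invariants in $H^2$ of a fibre come from $H^2(X)$. They are of type $(1,1)$ and include an ample class, so they form a non-degenerate subspace. Let $\mathbb L$ be the orthogonal local system. It has no flat sections, it is spanned by vanishing cycles, and $\omega$ takes values in it. The Leray spectral sequence gives
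$$H=H^1(\mathbb P^1,j_*\mathbb L),$$
where $j$ is the inclusion of the complement of the $u_i$.

Near $u_i$ put $x=u_i+\zeta^2/2$, and let $\delta_i$ be the vanishing cycle, so that $(\delta_i,\delta_i)=2$. Let $G$ be the space of $\mathbb L$-valued holomorphic one-forms $\alpha$ on $\mathbb P^1\setminus\{u_i\}$ such that, at every $u_i$:

- the component of $\alpha$ in $\delta_i^\perp$ extends holomorphically;
- $\alpha^{(i)}=\frac12(\delta_i,\alpha)$ is meromorphic in $\zeta$.

We expand
$$\alpha^{(i)}=\sum_{k\ge0}\Big(q_{i,k}\frac{\zeta^{2k}}{(2k-1)!!}+p_{i,k}\frac{(2k+1)!!}{\zeta^{2k+2}}\Big)\mathrm d\zeta .$$
This maps $G$ to $W=\bigoplus_{i=1}^r\mathbb C(\!(\zeta^2)\!)\,\mathrm d\zeta$. The map is injective, by analytic continuation and because vanishing cycles span $\mathbb L$.

Writing $I=(i,k)$, give $W$ the symplectic form
$$\{\alpha,\beta\}=\sum_i\operatorname*{Res}_{\zeta=0}\Big(\int\alpha^{(i)}\Big)\beta^{(i)}=\sum_I\big(q_I(\alpha)p_I(\beta)-p_I(\alpha)q_I(\beta)\big).$$
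Set $W_+=\{p=0\}$ and $G_+=G\cap W_+$. Vector fields act by the Lie derivative $\mathcal L_\xi=\mathrm d\,\iota_\xi$.

By the Morse lemma, $\int_{\delta_i}\Omega/\mathrm dx$ is $\zeta$ times a unit. Thus
$$\omega\in G_+,\qquad q_{i,0}(\omega)=0,\qquad q_{i,1}(\omega)\ne0 .\tag{2.1}$$

A form $\alpha\in G$ has local primitives, unique up to sections of $j_*\mathbb L$. It therefore has a class $[\alpha]\in H$, and $[\omega]=[\Omega]$.

Consider a holomorphic family of fibred threefolds and a tangent vector $v$ to its base. Let $\nabla_v\alpha\in G$ be the derivative of a family of forms at fixed $x$. Let a dot denote the derivative along $v$ at fixed $\zeta$. Then
$$[\nabla_v\alpha]=\nabla_v[\alpha],\qquad \dot\alpha=\nabla_v\alpha+\mathcal L_\upsilon\alpha,\qquad \upsilon=(\dot u_i\,\partial_x)_{i=1}^r .\tag{2.2}$$
Differentiating (2.1), we find
$$\eta_v:=\nabla_v\omega\in G_+,\qquad \dot u_i=-q_{i,0}(\eta_v)/q_{i,1}(\omega).\tag{2.3}$$

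**Lemma 2.2.**

1. *$\{\alpha,\beta\}=\{[\alpha],[\beta]\}$ for $\alpha,\beta\in G$.*
2. *The map $G_+\to H$ has image $T$. Its kernel is the three-dimensional space $N=\{\mathcal L_\xi\omega:\xi\in\mathfrak{sl}_2\}$.*
3. *The image of $G$ in $W/W_+$ is the annihilator of $N$.*

**Proof.** (1) is Riemann's bilinear relation. Subtract from $\alpha$ the differential of a local primitive cut off near each $u_i$, and apply Stokes' formula.

(2) The kernel consists of the differentials of bounded sections, so it is $N$ by Lemma 2.1. The image is isotropic by (1). Since $H^2(X,\mathcal O)=0$ and $H^1(X,\pi^*\mathcal O(1))=0$, the fibration extends to the Kuranishi family. By (2.3) the image then contains the Lagrangian $T$, so it equals $T$.

(3) By Serre duality, a polar part is realised in $G$ exactly when its residue pairing with every bounded section $\varphi$ vanishes. This is its symplectic pairing with $\mathrm d\varphi\in N$. $\square$

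For a spectral curve every polar part is realised, which is what allows one to define $\omega_{0,2}$. Here $N$ is the obstruction.

## 3 The quantum Airy structure

### 3.1 Virasoro operators and Gaussian averages

For $w\in W$, quantise the linear function $\{w,\cdot\}$ as
$$\hat w=\sum_I\big(\hbar\, q_I(w)\partial_I-p_I(w)\,q_I\big),\qquad \partial_I=\partial/\partial q_I .$$
For $\xi=(\xi_i\partial_x)_i$ with $\xi_i\in\mathbb C[[x-u_i]]$, put $h_\xi(\alpha)=\frac12\{\mathcal L_\xi\alpha,\alpha\}$ and
$$L_\xi=\hbar^{-1}{:}h_\xi(q,\hbar\partial){:}+\frac1{16}\sum_i\xi_i'(u_i).$$
These are $r$ copies of the Witten–Kontsevich Virasoro operators. For a linear function $\lambda$ on $W$,
$$[L_\xi,\hat\lambda]=\widehat{\lambda\circ\mathcal L_\xi},\qquad [L_\xi,L_{\xi'}]=-L_{[\xi,\xi']}.\tag{3.1}$$

By Kontsevich's theorem [K], they annihilate $\tau=\prod_i\exp\big(\sum_g\hbar^{g-1}\mathcal F_g(q_{i,\bullet})\big)$, where
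$$\mathcal F_g(q)=-\frac{\delta_{g,1}}{24}\log(-q_1)+\sum_n\ \sum_{k_1,\dots,k_n\ne1}\frac{q_{k_1}\cdots q_{k_n}}{n!\,(-q_1)^{2g-2+n}}\int_{\overline{\mathcal M}_{g,n}}\psi_1^{k_1}\cdots\psi_n^{k_n}.$$

By (2.1) we may expand $\tau$ at $q=\omega$. We drop the constant term in genus one. Give $\hbar$ degree $2$ and $q-\omega$ degree $1$. Then $\log\tau$ has only terms of positive degree, finitely many in each degree. The identities proved below for polynomials thus apply to $\tau$ degree by degree.

A Lagrangian complement $\Lambda$ of $W_+$ has the form $\{q=Pp\}$ with $P$ symmetric. We also write $P$ for the operator $\sum P_{IJ}\partial_I\partial_J$. For $m\in W_+$ put
$$\langle\Psi\rangle_m=(e^{\hbar P/2}\Psi)(m).$$
By Wick's rule, this linear functional is characterised by
$$\langle1\rangle_m=1,\qquad\langle\hat w\Psi\rangle_m=\{w,m\}\langle\Psi\rangle_m\quad\text{for all }w\in\Lambda .\tag{3.2}$$

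By (2.1), $\xi\mapsto\mathcal L_\xi\omega$ is an isomorphism onto $W_+$. The operators $\hbar\,e^{\hbar P/2}L_\xi e^{-\hbar P/2}$ therefore form a quantum Airy structure in the variables $q-\omega$. It belongs to the $\mathbb Z_2$-invariant loop space class of [ABCO, §8]. Its partition function is $e^{\hbar P/2}\tau$ up to normalisation, and its amplitudes are computed by TR.

### 3.2 Definition of the free energies

Fix a basis $\xi_1,\xi_2,\xi_3$ of $\mathfrak{sl}_2$ with $[\xi_1,\xi_2]=\xi_3$ cyclically, and put $n_a=\mathcal L_{\xi_a}\omega$.

A *gauge* is a triple $\chi=(\chi_1,\chi_2,\chi_3)$ of finite linear combinations of the $q_{i,k}$ with $k\ge2$, such that $\chi_a(n_b)=\delta_{ab}$. Gauges form an affine space.

Gauges exist, even if we use only $i=1$. Indeed, suppose $q_{1,k}(\mathcal L_\xi\omega)=0$ for all $k\ge2$. Then $\iota_\xi\omega^{(1)}$ is $\sqrt{x-u_1}$ times a polynomial. It cannot branch at $\infty$, so it vanishes and $\xi=0$.

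Write $\chi_a=\{\gamma_a,\cdot\}$, with $\gamma_a\in W$ purely polar, and let $\Gamma$ be the span of the $\gamma_a$. Define
$$\Lambda_0=\{\alpha\in G:\ [\alpha]\in\mathcal A,\ \chi(\alpha)=0\},\qquad\Lambda=\Lambda_0\oplus\Gamma .$$
By Lemma 2.2, $\Lambda$ is isotropic and $\Lambda_0$ maps isomorphically onto the annihilator of $N$ in $W/W_+$. The image of $\Gamma$ is a complement of this annihilator. Hence $\Lambda$ is a Lagrangian complement of $W_+$, and defines a propagator $P$.

For $\xi\in\mathfrak{sl}_2$, the linear function $\mu_{a\xi}=\chi_a\circ\mathcal L_\xi$ involves only the $q_{i,k}$ with $k\ge1$. The Faddeev–Popov determinant is the cubic polynomial
$$\Delta=\det(\mu_{a\xi_b})_{a,b=1}^3,\qquad\Delta(\omega)=1 .\tag{3.3}$$

**Definition 3.1.** For $\eta$ in a formal neighbourhood of $0$ in $G_+$, set
$$Z(\eta)=\langle\Delta\,\tau\rangle_{\omega+\eta}=\exp\Big(\sum_{2g-2+n>0}\frac{\hbar^{g-1}}{n!}F_{g,n}(\eta,\dots,\eta)\Big).\tag{3.4}$$

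Equivalently, we apply the third-order operator $\Delta(q+\hbar P\partial)$ to $e^{\hbar P/2}\tau$ and restrict to $\omega+G_+$. Each $F_{g,n}$ is a finite sum over connected stable graphs. Edges carry $P$, vertices carry derivatives of the $\mathcal F_h$, and $\log\Delta$ is added to the vertex of genus one.

### 3.3 The Ward identity

Write $\langle\Psi\rangle$ for the function $\eta\mapsto\langle\Psi\rangle_{\omega+\eta}$ on $G_+$, and $\partial_a$ for its derivative along $n_a$. Repeated indices in $\{1,2,3\}$ are summed.

**Proposition 3.2.** *For $\xi\in\mathfrak{sl}_2$ we have $\langle L_\xi\Psi\rangle=\partial_a\langle\mu_{a\xi}\Psi\rangle$.*

**Proof.** Let $E_\xi(\Psi)$ be the left side minus the right side. We first check that $E_\xi$ satisfies the second condition in (3.2).

Let $w\in\Lambda_0$. The form $\mathcal L_\xi w$ lies in $G$ and has class zero. So $\mathcal L_\xi w-\mu_{a\xi}(w)n_a$ lies in $\Lambda_0$ and pairs trivially with $G$. Since $[L_\xi,\hat w]=-\widehat{\mathcal L_\xi w}$, we get
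$$\langle L_\xi\hat w\Psi\rangle=\{w,\omega+\eta\}\langle L_\xi\Psi\rangle-\hbar\,\mu_{a\xi}(w)\,\partial_a\langle\Psi\rangle .$$
Also $[\mu_{a\xi},\hat w]=-\hbar\mu_{a\xi}(w)$ and $\{w,n_a\}=0$. Hence $E_\xi(\hat w\Psi)=\{w,\omega+\eta\}E_\xi(\Psi)$.

For $w=\gamma_b$ we have $\hat w=\chi_b$. Both terms of $E_\xi(\chi_b\Psi)$ produce the same extra contribution $\langle\mu_{b\xi}\Psi\rangle$, so the condition holds again.

It follows that $E_\xi(\Psi)=c_\xi\langle\Psi\rangle$, where $c_\xi=E_\xi(1)$. The only part of $c_\xi$ which depends on $\eta$ is $\hbar^{-1}h_\xi(\omega+\eta)$. This vanishes by Lemma 2.2(1), so $c_\xi$ is a constant.

Applying the identity twice, and using (3.1), gives
$$\begin{aligned}\langle L_\xi L_{\xi'}\Psi\rangle={}&c_\xi c_{\xi'}\langle\Psi\rangle+c_\xi\,\partial_a\langle\mu_{a\xi'}\Psi\rangle+c_{\xi'}\,\partial_a\langle\mu_{a\xi}\Psi\rangle\\&+\partial_a\partial_b\langle\mu_{a\xi}\mu_{b\xi'}\Psi\rangle-\partial_a\langle(\chi_a\circ\mathcal L_\xi\mathcal L_{\xi'})\Psi\rangle .\end{aligned}$$
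All terms but the last are symmetric in $\xi,\xi'$. Antisymmetrising gives $c_{[\xi,\xi']}=0$. Since $\mathfrak{sl}_2$ is perfect, $c=0$. $\square$

For $\xi\in\mathfrak{sl}_2$, the second-order part of $L_\xi$ involves only the $\partial_{i,0}^2$. Let $\Phi$ be a polynomial in the $q_{i,k}$ with $k\ge1$. Then $L_\xi(\Phi\tau)=(V_\xi\Phi)\tau$, where $V_\xi$ is the derivation $q_{i,k}\mapsto q_{i,k}\circ\mathcal L_\xi$. Consequently
$$\langle(V_\xi\Phi)\,\tau\rangle=\partial_a\langle\mu_{a\xi}\Phi\,\tau\rangle .\tag{3.5}$$

### 3.4 Gauge independence

**Proposition 3.3.** *The function $Z$ descends to $T=G_+/N$ and does not depend on the gauge.*

**Proof.** Abbreviate $V_b=V_{\xi_b}$ and $\mu_{ab}=\mu_{a\xi_b}$. The cofactors are $M^{ab}=\frac12\epsilon^{acd}\epsilon^{bef}\mu_{ce}\mu_{df}$. We have $V_b\mu_{ce}-V_e\mu_{cb}=-\epsilon^{bef}\mu_{cf}$, so
$$V_bM^{ab}=-\epsilon^{acd}\mu_{cf}\mu_{df}=0 .$$
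Apply (3.5) to $\xi_b$ and $\Phi=M^{cb}$, and sum over $b$. This gives $\partial_cZ=0$, which is the first claim.

Now replace $\chi$ by $\chi+s\nu$, where $\nu(N)=0$. Let $\mathrm{pr}_s$ be the projection along $N$ onto $\ker(\chi+s\nu)$. The new $\Lambda_0$ is $\mathrm{pr}_s\Lambda_0$, so the new propagator is $\mathrm{pr}_sP\,\mathrm{pr}_s^{\mathsf T}$. The new average of $\Psi$ at $m=\omega+\eta$ is thus the old average of $\Psi(m+\mathrm{pr}_s(q-m))$. At $s=0$ we get
$$\frac{\mathrm d}{\mathrm ds}\langle\Psi\rangle=-\partial_a\langle\nu_a\Psi\rangle+\nu_a(m)\,\partial_a\langle\Psi\rangle .$$
For $\Psi=\Delta\tau$ the last term vanishes by the first claim.

On the other hand, $\mathrm d\Delta/\mathrm ds=M^{ab}V_b\nu_a=V_b(M^{ab}\nu_a)$. By (3.5),
$$\Big\langle\frac{\mathrm d\Delta}{\mathrm ds}\,\tau\Big\rangle=\partial_c\langle\mu_{cb}M^{ab}\nu_a\tau\rangle=\partial_a\langle\nu_a\Delta\tau\rangle .$$
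The two contributions cancel. This holds at every point of the affine space of gauges, so $Z$ is constant on it. $\square$

The signs of $\delta_i$ and $\zeta$ do not matter either, since the $\mathcal F_g$ are even up to an additive constant in genus one. Independence of the coordinate $x$ is proved next.

## 4 Dependence on the moduli

### 4.1 The variational formula

Consider a holomorphic family of triples $(X,\Omega,x\circ\pi)$ with a flat polarisation. We trivialise $T\cong H/\mathcal A$. The cohomology groups in Lemma 2.2 have constant dimension, so $P$ and $Z$ vary holomorphically.

**Proposition 4.1.** *For a tangent vector $v$ to the base, there is a scalar $c_v$, independent of $\eta$ and $\hbar$, such that*
$$(\partial_v-\partial_{\eta_v})\log Z=-\frac1{2\hbar}\sum_i\dot u_i\,q_{i,0}(\eta)^2+c_v .\tag{4.1}$$

**Proof.** By Proposition 3.3 we may let the gauge vary by $\dot\chi=-\chi\circ\mathcal L_\upsilon$. This preserves the condition $k\ge2$. Restoring the normalisation of $\chi$ only multiplies $\Delta$ by a scalar, which we absorb in $c_v$. We do the same with the constant dropped from $\tau$.

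By (2.2), the derivative of $\chi(\alpha)$ is now $\chi(\nabla_v\alpha)$. So $\nabla_v$ preserves $\Lambda_0$, and $\Lambda$ moves by the infinitesimal symplectic transformation $\mathcal L_\upsilon$.

Let $\eta\in G_+$ vary so that $\chi(\omega+\eta)$ and the class of $\omega+\eta$ in $H/\mathcal A$ stay constant. The total derivative is then $\partial_v-\partial_{\eta_v}$. Moreover $\nabla_v(\omega+\eta)\in\Lambda_0$, so the whole affine space $\omega+\eta+\Lambda$ moves by $\mathcal L_\upsilon$.

For fixed $\Psi$, the derivative of $\langle\Psi\rangle$ is then
$$\langle L_\upsilon\Psi\rangle-\langle L_\upsilon1\rangle\langle\Psi\rangle .$$
Indeed, both functionals vanish at $\Psi=1$. For an affine function $\lambda$ vanishing on $\omega+\eta+\Lambda$, both send $\hat\lambda\Psi$ to $\langle\widehat{\lambda\circ\mathcal L_\upsilon}\,\Psi\rangle$. These two properties determine them.

In the coordinates $\zeta$ we have $\dot\xi_b=[\upsilon,\xi_b]$. Hence $\dot\mu_{ab}=-\mu_{ab}\circ\mathcal L_\upsilon$, and $\dot\Delta\,\tau=-L_\upsilon(\Delta\tau)$. The derivative of $Z$ is therefore $-\langle L_\upsilon1\rangle Z$. Finally, $L_\upsilon1=\sum_i\dot u_iq_{i,0}^2/2\hbar$. $\square$

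Compare coefficients in (4.1). For $2g-2+n>0$ we obtain $\partial_vF_{g,n}=F_{g,n+1}(\eta_v,\cdot)$, which is Theorem 1.1(2). If the family only changes the coordinate $x$, then $\eta_v\in N$. So the $F_{g,n}$ do not depend on $x$.

**Proof of Theorem 1.1(1).** The only graph of type $(0,3)$ gives
$$F_{0,3}(\eta,\eta',\eta'')=-\sum_i\frac{q_{i,0}(\eta)\,q_{i,0}(\eta')\,q_{i,0}(\eta'')}{q_{i,1}(\omega)} .$$
For sections $\eta',\eta''$ of $G_+$, (2.2) gives
$$\{\eta'',\nabla_v\eta'\}=\{\mathcal L_\upsilon\eta',\eta''\}=\sum_i\dot u_i\,q_{i,0}(\eta')\,q_{i,0}(\eta'').$$
By (2.3) this equals $F_{0,3}(\eta_v,\eta',\eta'')$.

Rescaling $\Omega$ does not change $P$, so the homogeneity of $F_g$ follows from that of the $\mathcal F_g$.

Three terms contribute to $F_{1,1}(\omega)$. The vertices of genus one give $-r/24$. The loop gives zero, since $q_{i,0}(\omega)=0$. The determinant gives $\mathrm d\Delta(\omega)=3$. The sum is $3-r/24=1+e(X)/24$. $\square$

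### 4.2 The holomorphic anomaly

Any other polarisation has the form $\mathcal A'=\{\alpha+\Theta(\{\cdot,\alpha\}):\alpha\in\mathcal A\}$, with $\Theta\in\mathrm{Sym}^2T$. Identify $T$ with $G_+\cap\ker\chi$. The definition of $\Lambda$ gives $P'=P+\Theta$, so
$$Z^{\mathcal A'}=\exp\Big(\frac\hbar2\,\Theta^{ab}\frac{\partial}{\partial\eta^a}\frac{\partial}{\partial\eta^b}\Big)Z^{\mathcal A}.\tag{4.2}$$
Here and below, $a,b$ index a basis of $T$.

Take $\mathcal A$ flat and $\mathcal A'=\overline T$. Let $D$ be the Chern connection of the Hermitian form $h(\alpha,\beta)=\{\alpha,\bar\beta\}$ on $T$. It is the projection of $\nabla$ along $\overline T$. Since $\overline T$ is flat in holomorphic directions, the tensors in this polarisation satisfy $F_{g,n+1}=DF_{g,n}$.

For sections $\alpha,\beta$ of $T$, the definition of $\Theta$ gives
$$(\bar\partial_{\bar v}\Theta)\big(h(\cdot,\alpha),h(\cdot,\beta)\big)=\{\nabla_{\bar v}\bar\alpha,\bar\beta\}=\overline{C(v,\alpha,\beta)} .$$
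Thus $\bar\partial_{\bar v}\Theta^{ab}=\bar C_{\bar v}^{\,ab}$, with indices raised by $h$. Apply $\bar\partial$ to (4.2), and write $DF_1$ for $F_{1,1}$. For $g\ge2$ we obtain
$$\bar\partial_{\bar v}F_g=\frac12\,\bar C_{\bar v}^{\,ab}\Big(D_aD_bF_{g-1}+\sum_{k=1}^{g-1}D_aF_k\,D_bF_{g-k}\Big).\tag{4.3}$$
As $C(\Omega,\cdot,\cdot)=0$, only derivatives along $H^{2,1}$ occur.

In genus one we obtain $\bar\partial_{\bar v}F_{1,1}=\frac12\bar C_{\bar v}^{\,ab}C_{ab\,\cdot}$. By Theorem 1.1(1), the form
$$\vartheta=F_{1,1}-\Big(1+\frac{e(X)}{24}\Big)\partial\log|h(\Omega,\Omega)|$$
descends to the moduli space of $X$. With the Weil–Petersson metric $G_{i\bar\jmath}=-\partial_i\bar\partial_{\bar\jmath}\log|h(\Omega,\Omega)|$, it satisfies
$$\bar\partial_{\bar\jmath}\,\vartheta_i=\frac12\,C_{iab}\,\bar C_{\bar\jmath}^{\,ab}+\Big(1+\frac{e(X)}{24}\Big)G_{i\bar\jmath}.\tag{4.4}$$

Equations (4.3)–(4.4) are those of [BCOV], whose Euler number is that of the mirror, $-e(X)$. This completes the proof of Theorem 1.1. $\square$

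## 5 Degenerations

We now work in the setting of Theorem 1.2, shrinking $B$ when necessary.

### 5.1 Local curves

Choose small disjoint discs in $\mathbb P^1$ around the critical values of $X_0$. Index the singular points of its fibres by $j$. By versality of the $A_k$ unfoldings and the Morse lemma with parameters, the family has a local equation $vw=H_j(x,z)$ of one of two types:

- **Disc.** At a smooth point of $X_0$, $H_j=Q_b(z)-x$, where $Q_b$ is a polynomial unfolding of $z^{k+1}$.
- **Neck.** At a double point of $X_0$, $H_j=z^2-\sigma_b(x)$, where $\sigma_b$ is monic and quadratic, and $\sigma_0$ has a double root.

Let $\Sigma_j=\{H_j=0\}$, a finite cover of one of the chosen discs. We reserve $j=1$ for a non-degenerate critical point, where we take $z=\zeta$, and we choose a gauge supported there.

The vanishing cycles at $j$ span a root lattice, identified with the degree zero divisors on a fibre of $\Sigma_j$. These lattices are mutually orthogonal, and the local monodromy is trivial on their orthogonal complement.

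Integrate $\Omega$ over the circles $|v|=\text{const}$. This shows that the component of $\omega$ in the $j$-th lattice is the trace-free part of a form $y_j\,\mathrm dx$. Here $y_j(x,z)$ is holomorphic, and $\partial_zy_j\ne0$ because $\Omega$ does not vanish.

On a neck we may take $y_j=M_b(x)z$ with $M_b$ nowhere zero. Up to sign, $t_j=\frac1{2\pi\mathrm i}\oint M_bz\,\mathrm dx$. This is a unit times the discriminant of $\sigma_b$.

Extend $\mathbb L\otimes\mathcal O$ to a vector bundle $\mathcal E$ on $\mathbb P^1\times B$. On the $j$-th root lattice use the trace-free part of $x_*\mathcal O_{\Sigma_j}$, and on the orthogonal complement use the trivial extension. Let $\mathcal E'=\mathcal E^*\otimes K_{\mathbb P^1}$, which is described in the same way by dualising sheaves. For general $b$ we have $H^0(\mathcal E'_b)=G_+$. The forms $\nabla_v\omega$ are holomorphic sections of $\mathcal E'$ over all of $B$.

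Let $S$ be the span of the vanishing spheres. The exact sequence of $\mathbb P^1$ relative to the discs shows that $S^\perp$ consists of the classes of $\mathbb L$-valued cycles avoiding the discs. Periods on $S^\perp$, and in particular on $\mathcal A$, are thus defined for all $b$.

We call $\mathcal A$ *regular at $0$* if the period map $H^0(\mathcal E'_0)\to\mathcal A^*$ is onto. Using the sections $\nabla_v\omega$, we see that this holds if the $\mathcal A$-periods of $\Omega$ are part of a coordinate system.

**Lemma 5.1.** *We have $H^0(\mathcal E_0)=\{\iota_\xi\omega:\xi\in\mathfrak{sl}_2\}$. Hence the cohomology of $\mathcal E'_b$ has constant dimension near $0$. A general Lagrangian containing $S$ is regular at $0$.*

**Proof.** For the first claim, Lemma 2.1 reduces us to excluding flat sections. Each $\Sigma_j$ is connected at $b=0$, so a locally constant trace-free function on it vanishes. A flat section of $\mathcal E_0$ is therefore orthogonal to all the root lattices. It extends to a flat section of $\mathbb L$ for general $b$, so it is zero.

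It follows that $H^0(\mathcal E_0')/N$ has dimension $\frac12\dim H$. Its elements with zero periods on $S$ have no pole at the necks. They define classes in $H^3$ of an analytic small resolution of $X_0$, which is $S^\perp/S$. These classes form an isotropic subspace by the bilinear relation. The class map is injective by Lemma 2.1.

Counting dimensions, this subspace is Lagrangian and the period map to $S^*$ is onto. So $\mathcal A$ is regular exactly when $\mathcal A/S$ is transverse to this subspace. If $X_0$ is smooth, the subspace is $T$ by continuity. $\square$

### 5.2 The edges

For general $b$, each $\Sigma_j$ is an open subset of a rational curve. Equip it with $x$, $y_j$ and the standard bidifferential of that rational curve. This is an ordinary spectral curve.

Let $P^0$ be the direct sum of the propagators of these curves. By [DOSS] and [ABCO, §9], $e^{\hbar P^0/2}\tau=\prod_j\tau_j$, where $\tau_j$ is the TR partition function of $\Sigma_j$. Denote its amplitudes by $F^{(j)}_{g,n}$ and its correlators by $\omega^{(j)}_{g,n}$. The block $j=1$ of $P^0$ vanishes, so $P^0$ commutes with $\Delta$. With $R=P-P^0$, we get
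$$Z(\eta)=\Big(e^{\hbar R/2}\,\Delta\prod_j\tau_j\Big)(\omega+\eta).\tag{5.1}$$

The correlators have zero periods on the boundary circles of $\Sigma_j$. For a holomorphic form $\alpha$ with zero periods, inserting $\alpha$ in a leg of an amplitude amounts to the operation
$$\beta\longmapsto\frac1{2\pi\mathrm i}\oint_{\partial\Sigma_j}\Big(\int\alpha\Big)\beta\tag{5.2}$$
on one variable of the correlator. The primitive may be chosen separately on each boundary circle.

**Lemma 5.2.** *Contraction with $R$ is a continuous bilinear form in the restrictions of the correlators to a neighbourhood of $\bigcup_j\partial\Sigma_j$. This form is holomorphic in $b$ near $0$.*

**Proof.** Let $\beta$ be a bounded section of $\mathcal E'_b$ on thin annuli around the boundaries of the discs. Consider the Cousin problem
$$\alpha_{\rm out}-\alpha_{\rm in}=\beta-\gamma,\qquad\chi(\alpha_{\rm in})=0,\qquad\alpha_{\rm out}\text{ has zero }\mathcal A\text{-periods}.\tag{5.3}$$
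The unknowns are $\gamma\in\Gamma$ and holomorphic sections $\alpha_{\rm out}$ and $\alpha_{\rm in}$, outside and inside the discs respectively.

At $b=0$, Lemma 5.1 shows that $\Gamma$ maps isomorphically to $H^1(\mathcal E'_0)=H^0(\mathcal E_0)^*$. By regularity and a dimension count, $\chi$ and the $\mathcal A$-periods are linear coordinates on $H^0(\mathcal E_0')$. So (5.3) has a unique solution at $b=0$. It is a holomorphic family of linear equations between Banach spaces, so the solution operator is holomorphic near $0$.

Now take $b$ general. Let $\beta$ be a form of the kind appearing in the correlators of $\Sigma_j$, with polar part $p$, so that $q(\beta)=P^0p$. The form $\alpha_{\rm out}$ continues into the discs as $\alpha_{\rm in}+\beta-\gamma$, and belongs to $\Lambda_0$. Thus $\alpha_{\rm out}+\gamma$ is the element of $\Lambda$ with polar part $p$, and $q(\alpha_{\rm in})=Rp$.

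Since $S\subset\mathcal A$, the form $\alpha_{\rm in}$ has zero periods on the necks. The contraction with a second form is therefore (5.2), with $\alpha=\alpha_{\rm in}$. $\square$

Using Laurent expansions on the annuli, this bilinear form can be applied to any two variables of a multidifferential.

### 5.3 The vertices

We use two known results.

**(a)** For a holomorphic family of discs $x=Q_b(z)$ with $\mathrm dy\ne0$, the correlators extend holomorphically to $b=0$ away from the ramification point. This follows from the global form of the recursion [BE]; see [BBCKS].

**(b)** The Gaussian curve $y=c\sqrt{\sigma(x)}$, with $t=\frac1{2\pi\mathrm i}\oint y\,\mathrm dx$, has free energies $\frac{B_{2g}}{2g(2g-2)}t^{2-2g}$ for $g\ge2$ [IKT].

**Lemma 5.3.**

1. *All correlators $\omega^{(j)}_{g,n}$ with $n\ge1$ are holomorphic near $b=0$, for arguments near $\partial\Sigma_j$. On a neck, those with $2g-2+n>0$ are divisible by $t_j$.*
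2. *For $g\ge2$, $F_g^{(j)}$ is holomorphic on a disc. On a neck, $F_g^{(j)}-\frac{B_{2g}}{2g(2g-2)}t_j^{2-2g}$ is holomorphic and divisible by $t_j$.*

**Proof.** On a disc, (1) is (a). Homogeneity gives $(2-2g)F^{(j)}_g=F^{(j)}_{g,1}(y_j\,\mathrm dx)$, and (2) follows from (5.2).

On a neck, regard the coefficients of $\sigma$ as independent parameters. Let $\sigma(x,x')$ be the symmetric bi-affine function with $\sigma(x,x)=\sigma(x)$. The bidifferential and, up to sign, the recursion kernel are
$$\frac{zz'+\sigma(x,x')}{2zz'(x-x')^2}\,\mathrm dx\,\mathrm dx'\qquad\text{and}\qquad\frac{\mathrm dx_0}{4(x_0-x)\,z_0\,M(x)\,\mathrm dx}.$$
The involution $z\mapsto-z$ is global. The two residues in the recursion thus combine into an integral over a fixed circle, smaller than those carrying the other arguments. This proves holomorphy by induction.

When $\sigma$ has a double root, the bidifferential becomes $\mathrm dx\,\mathrm dx'/(x-x')^2$ on each sheet and vanishes between the sheets. The integrand for $(g,n)=(1,1)$ is then zero, and that for $(0,3)$ is holomorphic inside the circle. By induction all stable correlators vanish. They are therefore divisible by the discriminant of $\sigma$, hence by $t_j$.

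For (2), put $c=\oint Mz\,\mathrm dx\big/\oint z\,\mathrm dx$. This is holomorphic in the parameters, and at $b=0$ it is the value of $M$ at the double root. If the disc is small enough, $M_s=(1-s)M+sc$ vanishes nowhere for $0\le s\le1$.

Along this deformation $t_j$ is constant, and the derivative of $F_g^{(j)}$ is $F^{(j)}_{g,1}((c-M)z\,\mathrm dx)$. The inserted form has zero periods. By (5.2) and (1), the derivative is holomorphic and divisible by $t_j$. Integrate in $s$ and apply (b) at $s=1$. $\square$

### 5.4 Proof of Theorem 1.2

Expand the logarithm of (5.1) in connected graphs. By Lemmas 5.2 and 5.3, every graph with at least one edge and no external legs is holomorphic at $0$. For $g\ge2$ the remaining graphs give $\sum_jF_g^{(j)}$. This proves (2) for $g\ge2$.

If $X_0$ is smooth, there are no necks. All external legs are then given by (5.2), which proves (1).

In genus one, with $\eta=\nabla_v\omega$,
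$$F_{1,1}(\eta)=\mathrm d\Delta(\eta)+\sum_j\Big(F^{(j)}_{1,1}(\eta)+\frac12F^{(j)}_{0,3}(\eta,R)\Big).$$
On a neck, write $t_j\eta=\dot t_j\,\omega+\eta'$. The form $\eta'$ is holomorphic in $b$ and has zero periods. By (5.2) and Lemma 5.3(1), the contribution of $\eta'/t_j$ is holomorphic. A neck has two ramification points, so $F_{1,1}^{(j)}(\omega)=-\frac1{12}$. Also $F_{0,3}^{(j)}(\omega,\cdot,\cdot)=0$. This completes (2).

For (3), set $b=0$. By Lemma 5.3, the contributions of all graphs with a neck vertex vanish, once the polar terms have been subtracted. The other vertices are the non-degenerate critical points of $\widehat X$, with the same $\omega$ and $\Delta$. For these, $P^0=0$.

It remains to identify the edges. In (5.3), let $\beta$ be a polar part at these critical points. The periods of $\alpha_{\rm out}$ on $S$ vanish, so it has no pole at the necks. Its component in the monodromy invariants of $\widehat X$ has no pole anywhere, hence is zero. So $\alpha_{\rm out}$ belongs to the space $\Lambda_0$ of $\widehat X$, for the polarisation $\mathcal A/S$.

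Therefore $R$ is the propagator of $\widehat X$, and the remaining graph sum is $F_g(\widehat X)$. $\square$

## 6 Example: hypersurfaces of bidegree (2,4)

For an equation $f$ of bidegree $(2,4)$ on $\mathbb P^1\times\mathbb P^3$, let $\Omega$ be the Poincaré residue of $1/f$. A general member is Lefschetz, with $r=216$ and $e(X)=-168$.

Let $\tau_{\rm BCOV}$ be the analytic torsion invariant of Fang, Lu and Yoshikawa [FLY]. We use two of its properties. First, $-\frac12\partial_i\bar\partial_{\bar\jmath}\log\tau_{\rm BCOV}$ equals the right side of (4.4). Second, $\log\tau_{\rm BCOV}=O(\log|t|)$ in one-parameter degenerations [FLY, Y].

**Corollary 6.1.** *The $F_{g,n}$ extend to all smooth members, and satisfy the gap condition at the general singular member. Moreover*
$$\vartheta=-\tfrac12\,\partial\log\tau_{\rm BCOV},$$
*and $F_2$ is the only solution of (4.3) on the moduli space which is homogeneous of degree $-2$ in $\Omega$ and satisfies the gap condition.*

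**Proof.** The members for which $\pi$ has a degenerate critical point, or which are singular, form two irreducible hypersurfaces. The general member of one has a fibre with an $A_2$ point. The general member of the other has a double point at a node of a fibre.

Adding $(x-x_0)^2$ times a quartic preserves such a point over $x_0$, and moves all other fibres freely. By Bertini's theorem, the other critical points are generically non-degenerate. So Theorem 1.2 applies outside codimension two, and Hartogs' theorem gives the first claim.

For a flat polarisation write $F_{1,1}^{\mathcal A}=\mathrm dF_1^{\mathcal A}$. In special coordinates, $\Theta^{ab}C_{ab\,\cdot}=-\partial\log|\det h|$. By (4.2), the form $\vartheta+\frac12\partial\log\tau_{\rm BCOV}$ is locally $\partial$ of
$$2\,\mathrm{Re}\,F_1^{\mathcal A}-\frac12\log|\det h|-\Big(1+\frac{e(X)}{24}\Big)\log|h(\Omega,\Omega)|+\frac12\log\tau_{\rm BCOV}.$$
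This function is pluriharmonic by (4.4).

Near a general singular member, choose $\mathcal A$ regular. The function is then single-valued. It is $O(\log|t|)$ on transverse discs, by Theorem 1.2, the norm estimates of [S] and the bound on $\tau_{\rm BCOV}$. Our form is therefore a closed logarithmic one-form on a projective space, with poles along an irreducible hypersurface. Such a form is zero.

Finally, the difference of two solutions in genus two is holomorphic in $f$. The gap condition and Hartogs' theorem extend it to all $f$. It is thus a quadratic polynomial invariant under $\mathrm{SL}_4$. It vanishes because $\mathrm{Sym}^4\mathbb C^4$ is irreducible and not self-dual. $\square$

## 7 A list of problems

**Problem 7.1.** Is $F_g$ independent of the fibration? This is the analogue of symplectic invariance. Hypersurfaces of degree $(2,2,2,2)$ in $(\mathbb P^1)^4$ have four fibrations and are a natural test.

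**Problem 7.2.** Compare $F_g$ with the categorical enumerative invariants of $X$, and with the Gromov–Witten invariants of a mirror. Theorem 1.2(3) is the counterpart of the behaviour of the latter under conifold transitions [LR].

**Problem 7.3.** Find the factors which replace the Witten–Kontsevich tau function at fibres with infinite local monodromy.
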